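\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\AGL}{\mathrm{AGL}}\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\GaL}{\Gamma\mathrm{L}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Out}{\mathrm{Out}}\newcommand{\cl}{\mathrm{cl}}
\newcommand{\F}{\mathbb{F}}
\title{Fixed conjugacy classes and the sharp bound\\ in the non--coprime $k(GV)$--problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that $k(GV)\le (p^2+p-1)^{n/2}$ for every finite group $G$ and every faithful completely reducible $G$--module $V$ of order $p^n$. The bound is attained for every prime $p$ and every even $n$. The imprimitive case rests on new estimates for the number of conjugacy classes fixed by an element that permutes direct factors. The primitive case uses the classification of finite simple groups.
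\end{abstract}

\section{Introduction and notation}

Estimates for the number $k(X)$ of conjugacy classes of a finite group $X$ often come down to a semidirect product $GV$, where $V$ is a faithful $G$--module of order $p^n$. If $p\nmid|G|$, then $k(GV)\le|V|$ by the $k(GV)$--theorem, whose proof was completed in \cite{gmrs}. The non--coprime $k(GV)$--problem asks what remains true if $V$ is only assumed to be completely reducible.

For $p$--solvable $G$, Kov\'acs and Robinson \cite{kr} and Liebeck and Pyber \cite{lp} obtained $k(GV)\le c^n|V|$ with an absolute constant $c$. For arbitrary $G$, \cite{lp} gives a bound polynomial in $|V|$. Several kinds of primitive groups were treated by Guralnick and Tiep \cite{gt}, Guralnick and Mar\'oti \cite{gm}, and Fulman and Guralnick \cite{fga}. Hung, Mar\'oti and Mart\'{\i}nez Madrid \cite{hmm} treated full wreath products with a semiprimitive top group.

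The imprimitive case was taken up by Keller \cite[Theorem D]{keller}. Let $N$ be the kernel of a primitive action of $G$ on the summands $V_i$ of $V$. Keller showed that a bound $C|V|\log_2|V|$ passes from $NV$ to $GV$ under several restrictions, among them that $N/C_N(V_1)$ is small and that $F^*(G/N)$ is not a product of alternating groups. We remove all such restrictions and determine the best possible bound.

\medskip\noindent{\bf Theorem A.} {\it Let $G$ be a finite group and $V$ a faithful completely reducible $G$--module of order $p^n$. Then}
\[k(GV)\le (p^2+p-1)^{n/2}.\]
(See \ref{main} below.) Since $k(\AGL_2(p))=p^2+p-1$, equality holds for $G=\GL_2(p)^{n/2}$. The irreducible group $\GL_2(p)\wr C_{n/2}$ misses the bound by a factor of at most $n/2$. The following is immediate.

\medskip\noindent{\bf Corollary B.} {\it In the situation of Theorem A,}
\[k(GV)\le|V|^{\log_45},\qquad k(GV)\le(\sqrt5/2)^n|V|,\qquad k(GV)\le e^{n/2p}|V|.\]

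The first two bounds are attained by direct powers of $S_4$. The examples above show that no bound $C|V|\log_2|V|$, as proposed in \cite[Section 7]{keller}, holds in general. In the range $p\ge n+2$ considered at the end of that paper, however, we get $k(GV)<\sqrt e\,|V|$ unconditionally.

As in \cite{keller}, the central parameter is the number $k_x(N)=|C_{\cl(N)}(x)|$ of classes of a normal subgroup $N$ fixed by $x$. In Section 2 we sharpen Keller's estimates for it. Section 3 sets up an induction in which two further invariants are bounded together with $k(GV)$. Section 4 reduces to primitive modules, which occupy Sections 5 and 6. There we use the $k(GV)$--theorem and published tables of simple groups, their subgroups and their representations. Elementary numerical inequalities are stated without their verification, but the tightest cases are recorded.

For a module $W$ of order $p^n$ put
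\[b(W)=(p^2+p-1)^{n/2},\qquad \sigma(W)=b(W)/|W|=\beta^{n/2},\qquad \beta=1+p^{-1}-p^{-2}.\]
We abbreviate $b=b(V)$ and $\sigma=\sigma(V)$. We write $\pi(s)$ for the number of partitions of $s$, and $G_v$ for $C_G(v)$. We freely use that $k(X)\le k(N)k(X/N)$ for $N\unlhd X$, and that $k(X)\le|X:H|k(H)$ and $k(H)|H|\le k(X)|X|$ for $H\le X$ (see \cite{gallagher}).

\section{On classes fixed by a permutation of direct factors}

We begin with standard facts; compare \cite{gallagher} and \cite[Section 2]{keller}.

\begin{lem}\label{basic}
Let $N\unlhd X$ and $J=X/N$.

(a) $k_x(N)=|N|^{-1}\sum_{y\in xN}|C_N(y)|$. If $M\unlhd X$ and $M\le N$, then
\[k_x(N)\le k_x(N/M)\max_{y\in xN}k_y(M).\]

(b) Summing over the commuting pairs of $J$, we have
\[k(X)\le\frac1{|J|}\sum_{(x,y)}\ \min_{z\in\langle x,y\rangle}k_z(N).\]
So if $k_x(N)\le T$ for all $x\notin N$, then $k(X)\le k(N)/|J|+(k(J)-1/|J|)T$. If moreover $k(N)\le B$ and $(k(J)+1)T\le B$, then $k(X)\le B$. If $|J|=2$, then $2k(X)=k(N)+3k_x(N)$ for $x\notin N$.

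(c) If $N$ is elementary abelian with dual $N^*$, then a commuting pair $(x,y)$ of $J$ lifts to $0$ or $|N||C_{N^*}(x,y)|$ commuting pairs of $X$. The second number is correct if $X$ splits over $N$.
\end{lem}
\begin{proof}
(a) An element $h\in N$ commutes with $|C_N(h)|$ elements of $xN$ if $x$ fixes its class, and with none otherwise. For the inequality use $|C_N(y)|\le|C_{N/M}(y)||C_M(y)|$.

(b) At most $k(J_\vartheta)$ irreducible characters of $X$ lie over $\vartheta\in\mathrm{Irr}(N)$, with equality if $J$ is cyclic. Sum $k(J_\vartheta)|J_\vartheta|/|J|$ over all $\vartheta$, and apply Brauer's permutation lemma.

(c) The lifts are the solutions of an affine equation on $N\times N$ whose linear part has image $[N,x]+[N,y]$.
\end{proof}

Consequently, if $x\in\GL(V)$ normalizes $H\le\GL(V)$, then
\begin{equation}\label{pairs}
k_x(HV)=\frac1{|H|}\sum_{y\in xH}\ \sum_{h\in C_H(y)}|C_{V^*}(y,h)|.
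\end{equation}

Let $\kappa(X)$ be the product of the class numbers of the composition factors of $X$. For $Y\unlhd X$ put
\[\Lambda(X,Y)=\frac1{|X|}\sum_{g\in X}|C_{X/Y}(g)||C_Y(g)|=\sum_{g\in\cl(X/Y)}k_g(Y).\]
This is the upper bound for $k(X)$ in \cite[Lemma A]{keller}. Clearly $\Lambda(X,Y)\le k(X/Y)k(Y)\le\kappa(X)$.

\begin{lem}\label{mult}
If $M,Y\unlhd X$, then $\Lambda(X,Y)\le\Lambda(X/M,YM/M)\,\Lambda(M,Y\cap M)$.
\end{lem}
\begin{proof}
We have $|C_{X/Y}(g)||C_Y(g)|\le|C_{X/YM}(g)||C_{YM/M}(g)|\,\chi(g)$, where $\chi$ is the permutation character of $X$ on $M/(Y\cap M)\times(Y\cap M)$. The average of $\chi$ over a coset of $M$ is at most its average over $M$.
\end{proof}

The next lemma refines \cite[Lemmas 2.3 and 4.2]{keller}.

\begin{lem}\label{cycle}
Let $Y$ be a subdirect product of $X_1\times\dots\times X_\ell$. Let $x$ be an automorphism of this product that permutes the factors cyclically and normalizes $Y$. Then $k_x(Y)\le\kappa(X_1)$. If $\ell=2$, then $k_x(Y)\le\Lambda(X_1,Y\cap X_1)$.
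\end{lem}
\begin{proof}
Let $M_1$ be a minimal characteristic subgroup of $X_1$, with conjugates $M_i\le X_i$, and put $M=Y\cap\prod M_i$. By \ref{basic}(a) and induction it suffices to show that $k_y(M)\le\kappa(M_1)$ for $y\in xY$.

If $M_1$ is abelian, then $k_y(M)=|C_M(y)|\le|M_1|$. Let $M_1=S^j$ with $S$ nonabelian simple. The projections of $M$ are normal in the $M_i$, so $M$ is a direct product of diagonal copies of $S$. Every $y$--orbit of these copies contains one that projects nontrivially into $M_1$. Hence there are at most $j$ orbits, and $k_y(M)\le k(S)^j$.

Now let $\ell=2$, $X_0=Y\cap X_1$ and $D=X_0\times X_0^x$, so that $Y/D\cong X_1/X_0$. We count the commuting pairs $(y,g)\in xY\times Y$. Such a pair is determined by $y$ and the first coordinate $g_1$ of $g$. Given $g_1$, there are at most $|C_{X_1/X_0}(g_1)|$ choices for $yD$. As $d$ runs over $D$, the automorphism of $X_1$ induced by $(yd)^2$ is that induced by $y^2u$, where $u$ runs $|X_0|$ times over $X_0$. It has to fix $g_1$, which leaves at most $|X_0||C_{X_0}(g_1)|$ choices for $d$. Sum over $g_1$ and divide by $|Y|=|X_1||X_0|$.
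\end{proof}

\section{The general tools}

Put $\lambda(G,V)=\max_{N\unlhd G}\Lambda(GV,NV)$. Let $\gamma_2=1/5$, and $\gamma_p=1/3$ for odd $p$. We prove the following form of Theorem A.

\begin{thm}\label{main}
Let $V\ne0$ be a faithful completely reducible $\F_pG$--module. Then
\[{\rm(I)}\ \ k(GV)\le b,\qquad {\rm(II)}\ \ \lambda(G,V)\le b^2/3\ \text{ if }|V|>3,\qquad {\rm(III)}\ \ \kappa(GV)\le\gamma_p\,b^3.\]
\end{thm}

For $|V|=2,3$ we have $\lambda(G,V)\le2,4$, respectively. {\it From now on we argue by induction on $|V|$, for all primes simultaneously, and then on $|G|$.} So (I) holds for the proper normal subgroups of $G$.

If $V=V_1\oplus V_2$ is reducible, then $C_G(V_1)V_2$ is normal in $GV$ with quotient $(G/C_G(V_1))V_1$, and $C_G(V_1)$ is completely reducible on $V_2$. All three statements then follow by induction, (II) from \ref{mult} and $(2/5)^2<1/3$. Thus {\it $V$ is irreducible}.

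We quote the following results.
\begin{itemize}
\item[(R1)] If $P\le S_t$, then $k(P)\le2^{t-1}$ \cite{lp}, and $k(P)\le5^{(t-1)/3}$ for $t\ge4$ \cite{gam}. If $P$ is primitive and $A_t\not\le P$, then $|P|\le2^{t-1}$ apart from 24 listed groups \cite[Corollary 1.4]{maroti}.
\item[(R2)] Call a primitive group $P$ of degree $t$ a {\it Cameron group} if $A_h^r\le P\le S_h\wr S_r$, $h\ge5$, acting on $r$--tuples of $j$--subsets. Any other primitive group with nonabelian socle has minimal degree at least $3t/7$ \cite{gmag} and satisfies $k(P)<t^{1.9}$ \cite[Theorem 1.1]{gg}.
\item[(R3)] An almost simple primitive group $A$ of degree $t$ has $k(A)<t/2$, unless the action is isomorphic to that of an alternating or symmetric group on subsets, or of a linear group on points, or is listed with its class number in \cite[Table 1]{gg}. The groups of Lie type in that table, other than linear ones, have socle $U_3(3)$, $U_4(2)$, $U_4(3)$, $\Sp_6(2)$, $\Omega_8^\pm(2)$, $\Sp_8(2)$, and at most $16,25,61,30,67,81$ classes, respectively \cite[Theorem 1.2]{gg}.
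\item[(R4)] An almost simple group of Lie type of untwisted rank $r$ over $\F_q$ has at most $100q^r$ classes \cite{fg}. By Dickson's list, a subgroup of $\mathrm{PGL}_2(q)$ has at most $q+2$ classes.
\item[(R5)] $k(M)^2\le|M||F(M)|$ for every finite group $M$ \cite{gr}.
\end{itemize}

\begin{lem}\label{local}
Let $U$ be a normal subgroup of prime power order of a group $M$. Let $W$ be the direct sum of some factors below $U$ of a chief series of $M$. If $C_M(W)=U$ and $|W|<|V|$, then $k(M)\le|U|\,\sigma(W)$.
\end{lem}
\begin{proof}
Lifting commuting pairs of $M/U$ by \ref{basic}(c) gives $k(M)\le(|U|/|W|)\,k((M/U)W)$. Apply (I) to $W$.
\end{proof}

We have $k(GV)=\sum k(G_v)$, summed over the orbits of $G$ on $V^*$. Our case distinctions and estimates for primitive modules are the same for $V$ and $V^*$, so there we write $V$ for $V^*$.

In the next two lemmas $G\le\GaL_m(K)$, where $V=K^m$, $m\ge2$ and $|K|=Q=p^f$. We put $Z=G\cap K^\times$. An element that is not $K$--linear fixes at most $|V|^{1/2}$ vectors.

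\begin{lem}\label{count}
(a) For $1\ne a\in G/Z$ let $F(a)$ be the largest $|C_V(g)|$ with $gZ=a$, and suppose that $F(a)\le Q^{m-\nu}$ for all such $a$. Then
\begin{align*}
k(GV)&\le k(G)+|V|/|G|+Q^{m-\nu}+\sum_{1\ne a\in\cl(G/Z)}F(a)\\
&\le|V|\big(|G|^{-1}+k(G/Z)(Q^{-\nu}+Q^{1-m})\big).
\end{align*}

(b) If $N\unlhd G$, then $k(GV)\le k(G)+k(G/N)\,|N|^{-1}\sum_{v\ne0}|N_v|^2$.

(c) If $k(G_v)\le c\,|G:G_vZ|$ for all $v\ne0$, then $k(GV)\le|Z|k(G/Z)+c|V|/|Z|$.
\end{lem}
\begin{proof}
Use $k(GV)=k(G)+\sum_{v\ne0}k(G_v)|G_v|/|G|$, and note that $G_v\cap Z=1$ for $v\neq0$. For (a), a given $a\ne1$ lies in the image of $G_v$ for at most $|Z|F(a)$ vectors $v$; now sum over the commuting pairs of $G/Z$. For (b), $k(G_v)|G_v|\le|N_v|^2k(G/N)|G/N|$. Part (c) is clear.
\end{proof}

\begin{lem}\label{second}
Suppose that $|V|>4$, that (I) holds for $G$, and that $k(G/N)\le b/3$ whenever $N\unlhd G$ and $N\not\le Z$. Then (II) holds.
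\end{lem}
\begin{proof}
If $N\not\le Z$, then $\Lambda(GV,NV)\le k(G/N)k(NV)\le b^2/3$.

If $N=1$, then $k(G)\le b-1$ gives $\Lambda(GV,V)\le|V|+(b-2)|V|/p$. This suffices unless $|V|=8$, where $\Lambda(GV,V)\le18$.

Let $1\ne N\le Z$. Then $k(G/N)\le b-2$. By (\ref{pairs}), $k_g(NV)\le Q^{m-1}+Q-2$ for $g\notin N$, and this is at most $b/3$ unless $|V|=9$. So $\Lambda(GV,NV)\le b+(b-3)b/3=b^2/3$. If $|V|=9$, then $k(G/N)k(NV)\le5\cdot6$.
\end{proof}

\section{Reducing to primitive modules}

\begin{lem}\label{kappa}
If $P\le S_t$, then $\kappa(P)\le3^{t-1}$. If $P$ is primitive and $t\ge2$, then $\Lambda(P,N)\le\frac13(11/4)^t$ for all $N\unlhd P$.
\end{lem}
\begin{proof}
By (R1) and the list mentioned there, a primitive group $P\ne S_4$ has $\kappa(P)\le\frac13(11/4)^t$. For $S_4$ we have $\kappa=24$ and $\Lambda\le12$. The first assertion follows by the usual induction along orbits and blocks.
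\end{proof}

Put $\rho_1=1$, $\rho_2=4/11$, and $\rho_\ell=3^{3-\ell}/8$ for $\ell\ge3$. For a permutation $x$ let $\omega(x)$ be the product of the $\rho_\ell$ over its cycle lengths $\ell$.

\begin{lem}\label{weights}
Let $P$ be primitive of degree $t$, where $3\le t<|V|$. Then
\[\Sigma:=\frac1{|P|}\sum_{xy=yx}\ \min_{z\in\langle x,y\rangle}\omega(z)\le1.\]
\end{lem}
\begin{proof}
Suppose first that $A_t\le P$. Every $x\ne1$ other than a transposition has $\omega(x)\le\rho_2^2$. For $C_3,S_3,A_4,S_4$ we find $\Sigma\le0.67,\ 0.88,\ 0.61,\ 0.88$. Let $t\ge5$.
\begin{itemize}
\item The pairs with $x=1$ contribute at most $1/60+\rho_2/12+\rho_2^2<0.18$.
\item If $x$ is a transposition, then for all but two $y\in C_P(x)$ one of $y,xy$ has weight at most $\rho_2^2$. As $|C_P(x)|\ge12$, this class contributes less than $0.18$.
\item The other cycle types, counted once each, contribute at most $\prod_{\ell\ge2}(1-\rho_\ell)^{-1}-1-\rho_2<0.56$.
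\item Classes that split in $A_t$ add at most $\prod_{\ell\ge3\ \rm odd}(1+\rho_\ell)-1<0.15$.
\end{itemize}
The second and fourth terms do not both occur, so $\Sigma<1$.

Now let $A_t\not\le P$, and let $\mu$ be the minimal degree of $P$. Since $\rho_\ell\le\rho_2^{\ell/2}$ for $\ell\ge2$, it suffices that $1/|P|+k(P)\rho_2^{\mu/2}\le1$.

If $P$ is affine and $t=r^i$, then $\mu\ge t-t/r$, and $k(P)\le(r^2+r-1)^{i/2}$ by (I). This suffices unless $t=8$ and $\mu=4$. Then $P=\AGL_3(2)$. One of its 11 classes moves 4 points, and the other nontrivial ones move at least 6. So $\Sigma\le1/|P|+2\rho_2^2+11\rho_2^3<1$.

For a Cameron group we have $k(P)\le2^{r-1}\pi(h)^r$. Also $\mu\ge2(h-2)$ if $r=1$ (so $j\ge2$), and $\mu\ge2h^{r-1}$ if $r\ge2$. This suffices.

In the remaining cases (R2) suffices if $t\ge30$. If $t<30$, then $P$ is almost simple, and the list of these groups (see \cite{atlas}) shows that $k(P)\le t+3$. Moreover $\mu\ge\max(6,3t/7)$ if $t\ge8$, while $\mu=4$ and $k(P)\le7$ if $t\le7$. This suffices as well.
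\end{proof}

\begin{prop}\label{imprim}
\ref{main} holds if $V$ is imprimitive.
\end{prop}
\begin{proof}
Write $V=V_1\oplus\dots\oplus V_t$ with $t\ge2$, so that $G$ induces a primitive group $P=G/N$ on the summands. Put $B=b(V_1)$. As $V$ is irreducible, $|V_1|\ge3$.

The kernels of the affine actions of $NV$ on $V_1\oplus\dots\oplus V_i$ form a normal series. Its factors have the form $H_iV_i$, with $H_i$ completely reducible by Clifford's theorem. So \ref{mult}, \ref{kappa} and induction give
\[\kappa(GV)\le3^{t-1}(\gamma_pB^3)^t\le\gamma_pb^3,\qquad \lambda(G,V)\le\tfrac13(11/4)^t\,(4B^2/11)^t=b^2/3.\]

Let $x\in G$. Form the analogous series along the cycles $\Delta$ of $x$. A factor has the form $HV_\Delta$, where $V_\Delta=\bigoplus_{i\in\Delta}V_i$ and $H$ is completely reducible. Let $H_1$ be the group induced by $H$ on one summand, say $V_1$, and let $y\in xN$.

If $|\Delta|=1$, then $k_y(HV_\Delta)\le B$. If $|\Delta|=2$, then \ref{cycle} gives $k_y(HV_\Delta)\le\lambda(H_1,V_1)$. This is at most $B^2/3$, or at most $4=\rho_2B^2$ if $|V_1|=3$.

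Let $|\Delta|\ge3$. Fixed vectors of an element of $yH$ are determined by their first coordinate. A nontrivial $h\in H$ commuting with such an element is nontrivial on $V_1$. Thus (\ref{pairs}), \ref{cycle} and (III) give
\[k_y(HV_\Delta)\le|V_1|\Big(1+\frac{\kappa(H_1)-1}p\Big)\le\frac{B^3}8\le\rho_{|\Delta|}B^{|\Delta|}.\]
(If $|V_1|=3$, use $\kappa(H_1)\le2$.)

By \ref{basic}(a), $k_x(NV)\le B^t\omega(x)$. For $t\ge3$, (I) now follows from \ref{basic}(b) and \ref{weights}. For $t=2$ we get $2k(GV)\le B^2+3\cdot B^2/3$, unless $|V_1|=3$. In that case $2k(GV)\le9+3\cdot4<2b$.
\end{proof}

\section{Tensor products and extraspecial groups}

From now on $V$ is primitive. By the standard structure theory (see \cite[Sections 1, 2]{mw} and \cite[Section 4.6]{kl}), one of the following holds.
\begin{itemize}
\item[(i)] $G\le\GaL_1(p^n)$.
\item[(ii)] Some nonabelian normal subgroup of $G$ is reducible on $V$.
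\item[(iii)] $G$ has a normal $r$--subgroup $N$ that is irreducible on $V$, and $G$ is irreducible on $N/Z(N)$. Here $N$ is extraspecial, or $r=2$ and $N$ is the central product of $C_4$ with an extraspecial group of order at least $32$.
\item[(iv)] $G$ has a normal subgroup $N$ that is irreducible on $V$ and is a central product of $t\ge1$ conjugate quasisimple groups.
\end{itemize}
Indeed, if a maximal abelian normal subgroup $A_0$ is self--centralizing, then (i) holds. Otherwise take $N\unlhd G$ minimal subject to $N\le C_G(A_0)$ and $N\not\le A_0$.

In (iii) and (iv) we put $K=\mathrm{End}_N(V)$ and use the notation of \ref{count}, so that $Z=C_G(N)$. Whenever a field $K$ is given, $s=\sigma(K)$.

\begin{prop}
\ref{main} holds in case (i).
\end{prop}
\begin{proof}
By \cite{gm}, $k(GV)\le|V|$ unless $GV$ is $D_8$ or $S_4$, and then $k(GV)=5=b$. Statement (III) follows from $|G|\le n(|V|-1)$. Next,
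\[\lambda(G,V)\le\sum_{g\in\GaL_1(p^n)}|C_V(g)|=2n(|V|-1),\]
which gives (II) unless $|V|=4$ or $8$. In these two cases $\Lambda(GV,V)\le7,14$, and $k(G/N)k(NV)\le8,24$ for $N\ne1$, respectively.
\end{proof}

\begin{prop}\label{tensor}
\ref{main} holds in case (ii).
\end{prop}
\begin{proof}
The normal subgroup acts homogeneously. So $G$ preserves, semilinearly, a decomposition $V=W\otimes_KU$ with dimensions $w\ge u\ge2$. Let $N=G\cap\GL(W)$ and $J=G/N\le\mathrm P\GaL(U)$. Let $\hat N=K^\times N$, and let $\hat J$ be the preimage of $J$ in $\GaL(U)$. Then $\hat N$ is completely reducible on $W$, and $\hat J$ is irreducible on $U$. As $uw\ge u+w$, (III) follows by induction.

By (I), $k(\hat N)\le b(W)-1$. Indeed $k(\hat N)\le b(W)-2$ unless $\hat N$ is regular on $W\setminus\{0\}$. The same holds for $\hat J$ on $U$. If $u=2$, then $k(J)\le f(Q+2)$ by (R4), and $k(J)\le3,5,7$ for $Q=2,3,4$.

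The case $Q=u=w=2$ does not occur, since then $G\le S_3\times S_3$ and $F(G)$ is cyclic of order 3, whence $|G|\le6$. In all other cases $k(G)\le k(N)k(J)\le b/3$. (For $Q=3$ and $w=2$ use $k(N)\le8$.) So (II) will follow from (I).

Let $T=\max_{x\notin N}k_x(NV)$. Let $y\notin N$ commute with $h\in N$. Then $y$ moves some point $\langle u_1\rangle$ of $U$, so it fixes no nonzero vector of $C_W(h)\otimes u_1$. Hence $|C_V(y,h)|\le|C_W(h)|^{u-1}$, and (\ref{pairs}) gives
\begin{equation}\label{T1}
T\le\sum_{h\in\cl(\hat N)}|C_W(h)|^{u-1}.
\end{equation}
Averaging over the cosets of $K^\times$, we obtain
\begin{equation}\label{T2}
T\le Q^{w(u-1)}+Q-2+\big(k(\hat N)-Q+1\big)\frac{\theta\,Q^{(w-1)(u-1)}}{Q-1}.
\end{equation}
Here $\theta=1$ if $Q=2$, and $\theta=1+Q^{-(w-2)(u-1)}+(Q-3)Q^{-(w-1)(u-1)}$ otherwise. In particular,
\begin{equation}\label{T3}
\frac{b(U)\,T}b\le R:=s^{u+w-uw}\Big(Q^{u-w}s^{-w}+\frac{\theta Q}{Q-1}\Big).
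\end{equation}
By \ref{basic}(b) it suffices to show that $(k(J)+1)T\le b$.

{\it Case $Q=2$, $u\ge3$.} If $w\ge5$, then $R\le1$. For $(u,w)=(3,3),(3,4),(4,4)$ use (\ref{T2}), noting that subgroups of $\GL_3(2)$ have at most 7 classes. Then $(k(J)+1)T$ is at most $1280$, $13312$, $368640$, while $b$ is at least $1397$, $15625$, $390625$.

{\it Case $Q=u=2$.} Here $J$ is $C_3$ or $S_3$, and $N\ne1$. If $w=3$, then $T\le18$ by (\ref{T1}). If $w\ge4$, then $T\le2^{w-1}b(W)$. Also $k(NV)\le2^{w-1}k(NW)+2^{2w-1}/|N|$ by (\ref{pairs}). So \ref{basic}(b) gives $k(GV)\le3\cdot2^{w-1}b(W)+2^{2w-1}/6\le b$.

{\it Case $Q\ge3$, $u=2$.} Let $w=2$. If $Q=3$, then (\ref{T1}) gives $T\le20$ for every completely reducible $\hat N\le\GL_2(3)$, and $6\cdot20<121$. If $Q\ge4$, then $k(\hat N)\le(Q-1)(Q+2)$, so $T\le4Q^2+Q-5$. This suffices; for $Q=5$ it gives $800<841$. If $w\ge3$, then (\ref{T3}) suffices unless $Q=w=3$. There $k(\hat N)\le34$, so $T\le220$, and $6\cdot220<1331$.

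{\it Case $Q\ge3$, $u=3$.} Let $J_0=J\cap\mathrm{PGL}(U)$. If $g\in\GL(U)$ is conjugate to $zg$ with $z\in K^\times$, then $z^u=1$. So each class of $J_0$ lifts to at least $(Q-1)/(3,Q-1)$ classes of its preimage, and $k(J)\le f\,(3,Q-1)\,b(U)/(Q-1)$. Together with (\ref{T3}) this suffices for $Q\ne4$. For $Q=4$ we have $R\le1$.

{\it Case $Q\ge3$, $u\ge4$.} Consider the classes of $J$ represented by a linear map with an eigenspace of dimension greater than $u/2$. Each of them lifts to at least $Q-1$ classes of the preimage of $J_0$, so their number $k_1$ is at most $b(U)/(Q-1)$.

If $y$ maps into any other class, then $|C_V(y,h)|\le|C_W(h)|^{u/2}$. This is clear for non--linear $y$. For linear $y$, the fixed space is a space of $\langle y\rangle$--homomorphisms from $C_W(h)^*$ to $U$, and we filter $C_W(h)^*$ by one--dimensional factors over $\bar K$. Hence $k_y(NV)\le T':=Q^{uw/2}(1+b(W)Q^{-u/2})$. By \ref{basic}(b) it is enough that $(k_1+1)T+2k(J)T'\le b$, and indeed
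\[\Big(\frac1{Q-1}+Q^{-4}\Big)R+2s^{u+w-uw}(Q^{-w}+Q^{-u/2})\le1.\qedhere\]
\end{proof}

\begin{prop}
\ref{main} holds in case (iii).
\end{prop}
\begin{proof}
Let $E=N/Z(N)$ have order $r^{2j}$, and put $H=G/C_G(E)$. Then $m=r^j$ and $K=\F_p[Z(N)]$. The index $\delta=|C_G(E):NZ|$ is at most 2, and $\delta=2$ forces $r=2$ and $Q=p^2$. A subgroup of index $\delta$ in $G/Z$ is an extension of $E$ by $H$. As $|E|<|V|$, induction and \ref{basic}(c) give
\[k(H)<b(E)=(r^2+r-1)^j,\qquad k(G/Z)\le\delta\,b(E),\qquad\kappa(G/Z)\le\delta\gamma_r\,b(E)^3.\]
This yields (III); for $|V|=9$ use $|G|\le48$.

It also yields $k(G)\le b/3$, unless $r=2$ and either $j=1$ or $(j,Q)=(2,3)$. In these cases $\delta=1$, and a normal subgroup $N_0\not\le Z$ satisfies $N\le N_0Z$ and $-1\in N_0$. So $k(G/N_0)\le\frac12(Q-1)k(H)\le b/3$, as $k(H)\le3$ or $9$, respectively. By \ref{second} it remains to prove (I). By the $k(GV)$--theorem we may assume that $p$ divides $|G|$.

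A noncentral element of $N$ fixes a subspace of dimension at most $m/r$. Every nonscalar linear element of $G$ either lies in $NZ$ or has such a commutator with an element of $N$. So \ref{count}(a) applies with $\nu=\lceil m(r-1)/2r\rceil$. It proves (I), unless $(r,j,Q)=(3,1,4)$, or $r=2$ and $(j,Q)$ is one of
\[(1,3),\ (2,3),\ (2,5),\ (2,9),\ (3,3),\ (3,5),\ (3,7),\ (4,3).\]

For $(3,1,4)$ we have $H\le\GL_2(3)$. The group $N$ has one regular orbit and four orbits of length 9. A vector in one of the latter has $|N_v|=3$, and $G_v/N_v$ embeds in $S_3\times C_2$. So $k(GV)\le33+8+4\cdot3\cdot6<125$. For $(1,3)$, $G$ is $Q_8$, $SD_{16}$, $\SL_2(3)$ or $\GL_2(3)$, and $k(GV)\le11$.

In the other cases we apply \ref{count}(b) to $NZ$. Let $a_1$ be the number of noncentral involutions of $NZ$. Let $a_2$ be the number of ordered pairs of them that generate a four--group avoiding $Z$. Then
\[\Omega:=\frac1{|NZ|}\sum_{v\ne0}|(NZ)_v|^2=\frac{Q^m-1+3a_1(Q^{m/2}-1)+a_2(Q^{m/4}-1)}{4^j|Z|}.\]
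Always $a_1\le2(4^j-1)$ and $a_2\le a_1(4^j-4)$. If $|Z|=2$, then $H\le O_{2j}^\pm(2)$. For the types $+,-$ the pair $(a_1,a_2)$ is then $(18,144),(10,0)$ if $j=2$, and $(70,2520),(54,1080)$ if $j=3$. We use $\Sp_4(2)\cong S_6$, $O_4^+(2)\cong S_3\wr C_2$, $O_4^-(2)\cong S_5$, and (R1) for $O_6^+(2)\cong S_8$.
\[\begin{array}{c|ccccccc}
(j,Q)&(2,3),-&(2,5)&(2,9)&(3,3),+&(3,5)&(3,7)&(4,3)\\\hline
\Omega\le&10&66\text{ or }78&260&340&4548&54960&123760\\
k(G/NZ)\le&7&11\text{ or }9&22&42&124&124&624\\
b&121&841&11^4&11^4&29^4&55^4&11^8
\end{array}\]
The two entries for $(2,5)$ belong to $|Z|=4$ and $|Z|=2$. As $k(G)\le\delta|Z|5^j$, (I) holds in every column. Two cases remain.

For $(2,3)$ of type $+$, the group $N$ has one regular orbit, and one orbit with $|N_v|=4$ for each of the six totally singular lines of $E$. Being irreducible, $H$ contains $C_3\times C_3$, so it has at most two orbits on these lines. A line stabilizer has at most 6 classes. Thus $k(GV)\le50+9+2\cdot4\cdot6<121$.

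For $(3,3)$ of type $-$, the group $N$ has 40 regular orbits, and one orbit with $|N_v|=4$ for each of the 45 totally singular lines. A nontrivial element of $O_6^-(2)$ fixes at most 15 of these lines \cite{atlas}. Counting commuting pairs gives
\[k(GV)\le250+40k(H)+4\big(45+15k(H)\big)\le12830<11^4.\qedhere\]
\end{proof}

\section{Quasisimple normal subgroups}

It remains to treat case (iv). Let $L$ be a quasisimple factor of $N$ and $S=L/Z(L)$. Let $A$ be the almost simple group induced by $N_G(L)$ on $S$. Then $V$ is a tensor product over $K$ of $t$ conjugates of an absolutely irreducible $KL$--module $W$ of dimension $w$, and $K$ is the field generated by the traces of $L$ on $W$. Class numbers and subgroups of small simple groups are taken from \cite{atlas}, and dimensions and fields of small modules from \cite{hm,bhr,kl}.

\begin{lem}
In case (iv), (I) implies (II) and (III).
\end{lem}
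\begin{proof}
We claim that $(Q-1)|\Out(S)|\le b(W)/3$. The group $S$ acts faithfully on the points of $W$. By \cite[Sections 5.1, 5.2]{kl}, its minimal permutation degree is at least $3|\Out(S)|$, unless $S$ is $A_5$, $A_6$ or $L_3(4)$. For these three the claim follows directly from the smallest possible $W$.

A normal subgroup not in $Z$ contains $N$. Since $k(G/N)\le2^{t-1}(Q-1)|\Out(S)|^t\le b/3$, \ref{second} gives (II).

If $t=1$, then $\kappa(G)\le k(S)b/3$ and $k(S)<b$. This gives (III), except possibly for $|V|=8$ or $16$, where $k(S)\le6$ or $14$ does so. If $t>1$, let $\hat A$ be the preimage of $A$ in $\GaL(W)$. Then $\kappa(G)\le3^{t-1}\kappa(\hat A)^t$ by \ref{kappa}, and (III) follows by induction.
\end{proof}

\begin{prop}
(I) holds if $t\ge2$.
\end{prop}
\begin{proof}
Let $N_1$ be the kernel of the action on the $t$ factors, and put $\kappa_0=\kappa(A)$. By (III) for $\hat A$ we have $\kappa_0\le b(W)^3/(3|W|)$. For $w\le4$, the lists of quasisimple subgroups in \cite{bhr} give $\kappa_0\le3fQ^{w-1}$, and $\kappa_0\le f(Q+5)$ if $w=2$.

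An element of $N_1\setminus Z$ fixes at most $F_2=Q^{m(w-1)/w}$ vectors. An element outside $N_1$ fixes at most $F_1=Q^{m(w+1)/2w}$ vectors. To see this for a linear element, consider one of its cycles, of length $\ell\ge2$. On the associated graded space of a suitable filtration it acts monomially, shifting words of length $\ell$ in $w$ letters cyclically. There are at most $(w^\ell+w)/2$ orbits of words.

Let $x\notin N_1$. By \ref{basic}(a) and \ref{cycle}, $k_x(N_1/Z)\le\kappa_0^{t-1}$. In (\ref{pairs}) we treat separately the terms with $h=1$, the zero vector, and the rest. A nonzero vector is fixed by at most one element in each coset of $Z$, so
\[k_x(N_1V)\le T:=F_1+\kappa_0^{t-1}\big(Q-2+\min(F_1,F_2)\big).\]
Now $k(G/N_1)\le2^{t-1}$, and $k(G/N_1)\le3$ for $t=3$. It follows that $(k(G/N_1)+1)T\le b$, unless $t=w=2$ and $Q\in\{4,5\}$. For $t=2$, $w=3$ and $Q=2,3$ one uses $\kappa_0=k(L_3(Q))=6,12$ here. The tightest case is $t=w=2$, $Q=7$, with $3\cdot991<3025$.

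In the two exceptions, $N=\Omega_4^+(Q)$ has one orbit of nonzero singular vectors and $Q-1$ orbits of nonsingular ones. As $A_5^2\le N_1/Z\le S_5^2$, we have $k(G)\le98(Q-1)$. For nonsingular $v$, $(N_1)_v$ is $A_5$ or $S_5$, so $k(G_v)\le14$. For singular $v$, $(N_1)_v$ is a subdirect product of two groups among $A_4,S_4,D_{10},F_{20}$, so $k(G_v)\le50$. Hence $k(GV)\le112(Q-1)+50\le b$.
\end{proof}

From now on $t=1$, so that $N=L$ and $A=G/Z$.

\begin{prop}
(I) holds if $L=\SL_m(Q)$ acts naturally.
\end{prop}
\begin{proof}
Let $G_0=G\cap\GL_m(Q)$, and suppose first that $G=G_0$. By \cite{fga}, $k(GV)<Q^m$ unless $G=\GL_m(Q)$, and
\[x_m:=k(\AGL_m(Q))=1+\sum_{i=1}^mk(\GL_i(Q)),\qquad k(\GL_i(Q))<Q^i.\]
Put $a=(Q^2+Q-1)^{1/2}$, so that $a^m\le b$. We have $x_2=a^2$ and $x_3=Q^3+Q^2-1\le a^3$. For $Q=2$ we also have $x_4=25$ and $x_5=52$. For all larger $m$, $Q^m+a^{m-1}\le a^m$. Thus $x_m\le a^m$.

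Now let $e=|G:G_0|>1$. Let $x\in G$ induce the field automorphism $z\mapsto z^{Q_0}$ of order $d>1$, where $Q=Q_0^d$. Each $y\in xG_0V$ acts on the connected algebraic group $\ASL_m$ as a Steinberg map. It commutes with the $Q$--Frobenius map and has fixed group isomorphic to $\ASL_m(Q_0)$. Shintani descent and (I) give $k_y(LV)\le k(\ASL_m(Q_0))\le b^{1/d}$. So $k_x(G_0V)\le(Q_0-1)b^{1/d}$ by \ref{basic}(a).

The cyclic group of order $d$ has $\varphi(d)\psi(d)$ generating pairs, where $\psi(d)=d\prod_{\ell\mid d}(1+1/\ell)$ with $\ell$ prime. Since $\psi(d)(Q_0-1)b^{1/d}\le b$ and $k(G_0V)\le b$, \ref{basic}(b) gives $k(GV)\le e^{-1}\sum_{d\mid e}\varphi(d)b=b$.
\end{proof}

In the remaining cases we often apply \ref{count}(c). For $v\ne0$ the image $H$ of $G_v$ in $A$ does not contain $S$. Put $A_1=HS$, and let $M$ be a maximal subgroup of $A_1$ containing $H$. Then $S\not\le M$, and
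\[\frac{k(H)}{|A:H|}=\frac{k(H)|H|}{|A|}\le\frac{k(M)}{|A_1:M|}.\]
So we may take for $c$ the maximum $c(S)$ of these ratios over all $A_1$ and $M$. It does not depend on the module.

\begin{lem}\label{max}
Let $S$ be of Lie type over $\F_q$ in characteristic $\ell$ and not isomorphic to an alternating group. Let $M$ be as above, and put $i=|A_1:M|$.

(a) Let $P=M\cap S$ be parabolic and $U=O_\ell(P)$. If $|U/\Phi(U)|<|V|$, then $k(M)\le|O_\ell(M)|\,\sigma(U/\Phi(U))$. Moreover $|O_\ell(M)|\le i$, except possibly for a Borel subgroup of $L_3(4)$, where $|O_\ell(M)|\le128$ and $i=105$.

(b) Let $M\cap S$ not be parabolic. If $S$ is linear, unitary or symplectic of dimension at least 5, or orthogonal of dimension at least 7, assume that its natural module is not larger than $V$. Then $k(M)\le i$, except possibly for $S\cong U_4(2)$, where $c(S)\le10/9$.
\end{lem}
\begin{proof}
(a) We have $C_{A_1}(U)\le U$ \cite[Section 2.6]{gls}. So $O_\ell(M)$ is the centralizer of the chief factors in $U/\Phi(U)$, and \ref{local} applies. Also $|U|<i$.

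An element of $O_\ell(M)\setminus U$ is an outer automorphism centralizing $P/U$. It therefore centralizes a Cartan subgroup and fixes the nodes of the Levi factor. This excludes a nontrivial field part and the exceptional graph automorphisms. So it is an ordinary graph automorphism of order $\ell\in\{2,3\}$, and $|O_\ell(M):U|=\ell$. Such an automorphism centralizes the Cartan subgroup only if $q=\ell$ or $S=L_3(4)$.

If $q=2$, at least two nodes lie outside the Levi factor, so $i\ge(1+2/q)|U|=2|U|$. If $q=\ell=3$, then $S=\mathrm P\Omega_8^+(3)$, all three end nodes lie outside the Levi factor, and $i>3|U|$.

(b) Suppose that $k(M)>i$. By (R5),
\begin{equation}\label{large}
|M||F(M)|>i^2.
\end{equation}
In particular $|M|^2>|A_1|$. The maximal subgroups of this size are known \cite{kl,bhr,ab,ls}. Comparing their orders with (\ref{large}) leaves only the following four types.

(1) $S$ is classical of dimension at least 5, and $M$ stabilizes a decomposition of the natural module $X$ into two summands of different dimensions. If $S$ is not linear, they are nondegenerate and of dimension at least 2. Applying (I) to the summands gives $k(M)\le|\Out(S)||X|^{7/6}<i$.

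(2) $M$ is the stabilizer of a nonsingular point in a unitary group of dimension at least 5 or an orthogonal group of dimension at least 7, up to triality. Or $M$ has one of the types
\begin{gather*}
O_d^\pm(q)<\Sp_d(q)\ \ (d\ge6,\ q\text{ even}),\qquad \Sp_4(q)<L_4(q),U_4(q)\ \ (q\ge3),\\
G_2(q)<\Sp_6(q),\Omega_7(q),\qquad B_4(q)<F_4(q),\qquad F_4(q)<E_6(q),{}^2E_6(q).
\end{gather*}
Here $M/F(M)$ is almost simple. Also $|F(M)|\le2$, except that $|F(M)|\le q+1$ for the unitary point stabilizers. For $F_4(q)$, (R4) gives $k(M)\le i$. Otherwise apply (R3) to the action of $M/F(M)$ on the $i_0$ singular points of its natural module. In each case $|F(M)|\,i_0/2\le i$, and for the exceptions in (R3) the listed class numbers give $|F(M)|\,k(M/F(M))\le i$.

(3) $(M\cap S,S)$ is one of
\[\begin{array}{llll}
(L_2(16).2,\Sp_4(4)),&(A_7,U_3(5)),&(L_3(4),U_4(3)),&(2^4{:}A_6,U_4(3)),\\
(U_4(3).2,U_6(2)),&(\Omega_8^+(2),\mathrm P\Omega_8^+(3)),&(J_2,G_2(4)).
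\end{array}\]
Here $k(M)\le17,15,49,448,122,318,27$, while $i=120,50,162,567,1408,28431,416$.

(4) $S$ is $L_2(7)$, $L_2(8)$, $U_3(3)$ or $U_4(2)$. For the first two, $k(M)\le i$ by inspection. For $U_3(3)$ we have $i=63$ and $k(M)\le40$. The maximal subgroups of $U_4(2)$ are $S_6$ and the parabolic subgroups in characteristics 2 and 3. For $S_6$ we have $k(M)\le22<36$. For the others \ref{local} gives $k(M)/i\le25/27,\ 50/45,\ 33/40,\ 37/40$.
\end{proof}

\begin{prop}
(I) holds if $S$ is of Lie type in characteristic $p$ and not isomorphic to an alternating group. (The groups $G_2(2)'$, ${}^2G_2(3)'$ and ${}^2F_4(2)'$ are not included here.)
\end{prop}
\begin{proof}
Let $S$ be defined over $\F_q$, where $q=p^{f_0}$. We may assume that $V$ is not the natural module of a linear group. We first show that \ref{count}(c) applies with $c=\sigma/\beta$. By the theorem of Borel and Tits and \ref{max}(b), only parabolic $M$ need attention.

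Suppose that $V$ is, up to automorphisms, the natural module of a symplectic, unitary or orthogonal group isomorphic to $S$ modulo scalars. If $v$ is nonsingular, we choose $M$ to contain the stabilizer of $\langle v\rangle$, and then $M$ is not parabolic. If $v$ is singular, we take for $M$ that stabilizer. Then \ref{local} applies with a module of order $|v^\perp/\langle v\rangle|=|V|/Q^2$, so $k(M)/i\le\sigma/\beta$.

For all other $V$ we have $|U/\Phi(U)|\le|V|/p^2$. This is seen from the following upper bounds for $\log_q|U/\Phi(U)|$ and lower bounds for $\log_q|V|$; the latter are from \cite[Section 5.4]{kl}.
\[\begin{array}{c|ccccc}
S&L_2&L_3,U_3&L_d,U_d\ (d\ge4)&\Sp_4&\Sp_d\ (d\ge6),\ \Omega_d\ (d\ge7)\\\hline
U/\Phi(U)&1&2&d^2/4&3&\lfloor(d+1)^2/8\rfloor,\ \lfloor d^2/8\rfloor\\
V&4\ (8/3\text{ if }3\mid f_0)&9/2&\max(8,\binom d2)&8&\binom d2-2\text{, or $V$ is spin}
\end{array}\]
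\[\begin{array}{c|cccccccccc}
S&{}^2B_2&{}^2G_2&G_2&{}^3D_4&{}^2F_4&F_4&E_6&{}^2E_6&E_7&E_8\\\hline
U/\Phi(U)&2&3&4&12&12&22&20&36&53&120\\
V&4&7&6&24&26&25&27&54&56&248
\end{array}\]
So \ref{max}(a) gives $k(M)/i\le\sigma/\beta$. For the exception $L_3(4)$ we have $k(M)\le200$ and $|V|\ge2^9$, with the same conclusion.

By \ref{count}(c) it now suffices to show that
\begin{equation}\label{kA}
(Q-1)k(A)\le\frac b2,\qquad\text{and}\qquad k(A)\le\frac{(p-1)\,b}{p^2+p-1}\quad\text{if }Z=1.
\end{equation}
For $Q\ge4$ the first inequality implies the second.

If $S=L_2(q)$, then $k(A)\le f_0(q+2)$. If $S=L_d(q)$ with $d\ge3$, then $k(A)\le2f_0q^d$ by \cite{fga}. These bounds give (\ref{kA}). The tightest cases are $L_2(16)$ on $4^4$ and $L_3(4)$ on $2^9$.

For the other groups, $S$ is transitive on the $A$--invariant set of highest weight lines. So $A$ has a faithful primitive action of degree at most $(|V|-1)/(Q-1)$. By (R3), either $k(A)<|V|/(2Q-2)$ or $A$ is one of the groups listed there. The bound $k(A)<|V|/(2Q-2)$ gives (\ref{kA}) unless $Q=2$ and $m\le8$. In that case $S$ is $L_3(2)$, $L_2(8)$ or one of the listed groups. For the listed groups, their class numbers give (\ref{kA}), except for $\Sp_6(2)$ on $2^6$. There $G$ is transitive on the nonzero vectors, and $k(GV)\le30+50<125$ by \ref{local}.
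\end{proof}

\begin{prop}
(I) holds if $S=A_h$ with $h\ge7$ and $V$ is the fully deleted permutation module.
\end{prop}
\begin{proof}
Here $Q=p$ and $m\ge h-2$. Let $p=2$. The stabilizers in $S_h$ are of the form $S_i\times S_{h-i}$ or $S_{h/2}\wr S_2$. Thus $k(S_hV)=55,64$ for $h=7,8$, and in general
\[k(S_hV)\le\tfrac12\sum_{i=0}^h\pi(i)\pi(h-i)+\tfrac32\pi(h/2),\]
where the last term is omitted for odd $h$. Hence $2k(S_hV)-3\le b$. By \ref{basic}(b) this covers both $S_h$ and $A_h$.

Let $p$ be odd, and use the first bound of \ref{count}(a) with $\nu=1$. Suppose that $a\in A$ has $h-\ell$ cycles and at least two fixed points. Then $V$ contains the permutation module of $S_{h-2}$, so $F(a)\le p^{m-\ell}$. For each $\ell$ there are at most $\pi(\ell)$ such classes. If $a$ has at most one fixed point, then $F(a)\le p^{\lfloor h/2\rfloor}$. There are at most $\pi(h)$ such classes, and at most 18 if $h=9$. Thus
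\[\frac{k(GV)}{|V|}\le\frac{(p-1)\pi(h)}{p^m}+\frac1{|G|}+\frac1p+\sum_{\ell\ge1}\frac{\pi(\ell)}{p^\ell}+\frac{\pi(h)}{p^{m-\lfloor h/2\rfloor}},\]
with 18 in the last numerator if $h=9$. The sum over $\ell$ is less than $0.786$ for $p=3$ and less than $0.316$ for $p\ge5$. So the right side is at most $\sigma$. The tightest case is $p=3$, $h=8$, with $1.96<2.01$.
\end{proof}

\begin{prop}
(I) holds in all remaining cases.
\end{prop}
\begin{proof}
{\it Suppose that $m\le10$.} By the $k(GV)$--theorem we may assume that $p$ divides $|A|$. By \cite{hm,bhr}, $S$ is one of the following groups.
\[\begin{array}{l|c}
S&c(S)\le\\\hline
L_2(q)\ (q=7,11,13,17,19),\ \Sp_6(2),\ \Omega_8^+(2)&1\\
L_2(8),\ U_3(3),\ U_4(2)&5/4\\
U_5(2)&50/33\\
L_3(4),\ U_4(3),\ {}^2B_2(8)&2\\
M_{11},\ M_{12},\ M_{22},\ J_1,\ J_2,\ J_3&1\\
A_h\ (5\le h\le10)&\pi(h-1)/h
\end{array}\]
The first four rows follow from \ref{max} and the orders of the parabolic subgroups. In the fifth row, (\ref{large}) leaves for $M\cap S$ only $M_{10}$ and $L_2(11)$ in $M_{11}$; $M_{11}$ in $M_{12}$; $L_3(4)$, $2^4{:}A_6$ and $2^4{:}S_5$ in $M_{22}$; and $U_3(3)$ and $2^{1+4}{:}A_5$ in $J_2$. For these $k(M)\le8,8,10,14,25,50,16,50$, while $i=11,12,12,22,77,231,100,315$. In the last row the maximum is attained by $S_{h-1}<S_h$.

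By \ref{count}(c) it suffices that
\[(Q-1)k(A)/|V|+c(S)/|Z(L)|\le\sigma.\]
In the fourth row $Z(L)\ne1$. The same holds for $A_8,A_9,A_{10}$, apart from $A_9$ on $2^8$, since their natural and fully deleted modules have been treated. The inequality holds for all the listed modules, the tightest case being $A_6$ on $3^4$, with four exceptions:
\begin{itemize}
\item For $A_6$ and $A_7$ on $2^4$, $G$ is transitive on the nonzero vectors, and $k(GV)\le21$.
\item For $A_9$ on $2^8$ we have $G=A_9$, so $c=14/9$ is admissible, and this suffices.
\item For $U_5(2)$ on $11^{10}$, \ref{count}(a) applies with $\nu=2$ by the next paragraph, and $k(A)\le47$.
\end{itemize}

We now recall two results of Guralnick and Saxl \cite{gs}. Suppose that for every element of prime order in $A$ some $\alpha$ of its conjugates generate a subgroup containing $S$. Then fixed spaces of nonscalar elements have codimension at least $m/\alpha$. For classical groups of dimension $d$, not isomorphic to alternating groups, one may take $\alpha=4$ if $d\le3$, $\alpha=6$ if $d=4$, and $\alpha=d$ if $d\ge5$, except that $\alpha=d+1$ for symplectic groups in even characteristic. One may take $\alpha=r+4$ for exceptional groups of untwisted rank $r$, and $\alpha=h-1$ for $A_h$ with $h\ge7$. Secondly, if $m>10$, then in the present cases every nonscalar linear element has eigenspaces of codimension at least 3 (\cite[Theorem 7.1]{gs}; see also \cite[Theorem 2.11]{bg}).

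{\it Suppose that $m\ge11$.} Put $\nu=\max(3,\lceil m/\alpha\rceil)$, or $\nu=3$ where no $\alpha$ has been named. By \ref{count}(a) it suffices that
\begin{equation}\label{test}
k(A)\le0.97\,\sigma Q^\nu.
\end{equation}
Already for $\nu=3$ the right side exceeds 270 if $Q\ge4$. It exceeds $26\cdot1.105^m$ and 78 if $Q=3$. It exceeds $7.7\cdot1.118^m$ and 26 if $Q=2$.

Let $S$ be sporadic or the Tits group. Then $k(A)\le194$, and $k(A)\le78$ if $m\le23$. This settles $Q\ge3$, and also $Q=2$ with $m\ge29$. If $Q=2$ and $m\le28$, then $k(A)\le26$, or $m\ge20$ and $k(A)\le60$, or $A=Co_1$ with $m=24$ and $k(A)=101$. So (\ref{test}) holds.

Let $S=A_h$. For $h\le8$ we have $k(A)\le22$. For $9\le h\le16$ we have $k(A)\le\pi(h)\le231$. Here $Q=2$ forces $m\ge16$, and $m\ge32$ if $h\ge11$, while $Q=3$ forces $m\ge32$ if $h\ge13$. For $h\ge17$ we have $m\ge h(h-5)/4$ by \cite{james,kt}. In each case (\ref{test}) holds.

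Finally let $S$ be of Lie type in a characteristic other than $p$. Use (R4) together with the Landazuri--Seitz bounds \cite[Section 5.3]{kl} and \cite{hm}. This gives (\ref{test}), except for the following groups. Their class numbers are bounded using \cite{atlas}, (R3), or $k(A)\le|\Out(S)|k(S)$.
\begin{itemize}
\item $L_3(4)$, $U_3(4)$, $U_4(2)$, $U_5(2)$, $\Sp_4(4)$, $\Sp_6(2)$, $G_2(4)$, ${}^2B_2(8)$, ${}^3D_4(2)$. Here $Q\ge3$ and $k(A)\le49$.
\item $U_4(3)$, $\mathrm{PSp}_4(5)$, $\mathrm{PSp}_6(3)$. Here $k(A)\le61,78,182$, and $Q\le3$ forces $m\ge20,40,78$.
\item The groups in the next two tables.
\end{itemize}
\[\begin{array}{c|ccccccc}
S&L_2(25)&L_2(27)&L_3(3)&U_3(3)&G_2(3)&U_3(5)&L_4(3)\\\hline
m\ge&12&13&11&11&14&20&26\\
k(A)\le&27&29&15&16&28&84&116
\end{array}\]
\[\begin{array}{c|cccccc}
S&\Omega_7(3)&\mathrm{PSp}_4(7)&\mathrm{PSp}_8(3)&U_6(2)&\Sp_8(2)&\Omega_8^+(2)\\\hline
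m\ge&27&24&40&21&35&28\\
k(A)\le&116&200&1640&276&81&318
\end{array}\]
In every case (\ref{test}) holds.
\end{proof}

This completes the proof of \ref{main}, and hence of Theorem A.

\begin{thebibliography}{99}\small
\bibitem{ab} S. H. Alavi, T. C. Burness, `Large subgroups of simple groups', {\it J. Algebra} {\bf 421} (2015), 187--233.
\bibitem{bhr} J. N. Bray, D. F. Holt, C. M. Roney-Dougal, `The maximal subgroups of the low-dimensional finite classical groups', Cambridge, 2013.
\bibitem{bg} T. C. Burness, M. Giudici, `Locally elusive classical groups', arXiv:1609.06452.
\bibitem{atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, `Atlas of finite groups', Oxford, 1985.
\bibitem{fg} J. Fulman, R. Guralnick, `Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements', {\it Trans. Amer. Math. Soc.} {\bf 364} (2012), 3023--3070.
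\bibitem{fga} J. Fulman, R. Guralnick, `Enumeration of conjugacy classes in affine groups', arXiv:2112.15219.
\bibitem{gallagher} P. X. Gallagher, `The number of conjugacy classes in a finite group', {\it Math. Z.} {\bf 118} (1970), 175--179.
\bibitem{gam} M. Garonzi, A. Mar\'oti, `On the number of conjugacy classes of a permutation group', {\it J. Combin. Theory Ser. A} {\bf 133} (2015), 251--260.
\bibitem{gg} D. Garzoni, N. Gill, `On the number of conjugacy classes of a primitive permutation group with nonabelian socle', arXiv:2012.05547.
\bibitem{gmrs} D. Gluck, K. Magaard, U. Riese, P. Schmid, `The solution of the $k(GV)$--problem', {\it J. Algebra} {\bf 279} (2004), 694--719.
\bibitem{gls} D. Gorenstein, R. Lyons, R. Solomon, `The classification of the finite simple groups, Number 3', Amer. Math. Soc., 1998.
\bibitem{gmag} R. Guralnick, K. Magaard, `On the minimal degree of a primitive permutation group', {\it J. Algebra} {\bf 207} (1998), 127--145.
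\bibitem{gm} R. Guralnick, A. Mar\'oti, `On the non-coprime $k(GV)$ problem', arXiv:1305.2725.
\bibitem{gr} R. Guralnick, G. R. Robinson, `On the commuting probability in finite groups', {\it J. Algebra} {\bf 300} (2006), 509--528.
\bibitem{gs} R. Guralnick, J. Saxl, `Generation of finite almost simple groups by conjugates', {\it J. Algebra} {\bf 268} (2003), 519--571.
\bibitem{gt} R. Guralnick, P. H. Tiep, `The non-coprime $k(GV)$ problem', {\it J. Algebra} {\bf 293} (2005), 185--242.
\bibitem{hm} G. Hiss, G. Malle, `Low-dimensional representations of quasi-simple groups', {\it LMS J. Comput. Math.} {\bf 4} (2001), 22--63; corrigenda, {\bf 5} (2002), 95--126.
\bibitem{hmm} N. N. Hung, A. Mar\'oti, J. Mart\'{\i}nez Madrid, `Wreath products and the non-coprime $k(GV)$ problem', arXiv:2412.20208.
\bibitem{james} G. D. James, `On the minimal dimensions of irreducible representations of symmetric groups', {\it Math. Proc. Cambridge Philos. Soc.} {\bf 94} (1983), 417--424.
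\bibitem{keller} T. M. Keller, `Fixed conjugacy classes of normal subgroups and the $k(GV)$--problem', arXiv:math/0504574.
\bibitem{kl} P. Kleidman, M. W. Liebeck, `The subgroup structure of the finite classical groups', Cambridge, 1990.
\bibitem{kt} A. Kleshchev, P. H. Tiep, `On restrictions of modular spin representations of symmetric and alternating groups', {\it Trans. Amer. Math. Soc.} {\bf 356} (2004), 1971--1999.
\bibitem{kr} L. G. Kov\'acs, G. R. Robinson, `On the number of conjugacy classes of a finite group', {\it J. Algebra} {\bf 160} (1993), 441--460.
\bibitem{lp} M. W. Liebeck, L. Pyber, `Upper bounds for the number of conjugacy classes of a finite group', {\it J. Algebra} {\bf 198} (1997), 538--562.
\bibitem{ls} M. W. Liebeck, J. Saxl, `On the orders of maximal subgroups of the finite exceptional groups of Lie type', {\it Proc. London Math. Soc.} {\bf 55} (1987), 299--330.
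\bibitem{mw} O. Manz, T. R. Wolf, `Representations of solvable groups', Cambridge, 1993.
\bibitem{maroti} A. Mar\'oti, `On the orders of primitive groups', {\it J. Algebra} {\bf 258} (2002), 631--640.
\end{thebibliography}
\end{document}
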